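\documentclass[a4paper,10pt]{amsart}
\usepackage{times}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,esint}
\usepackage[left=3.1cm,right=3.1cm,top=4cm,bottom=3cm]{geometry}
\usepackage[citecolor=blue,colorlinks=true]{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\Rn}{\mathbb{R}^{n}}
\newcommand{\RN}{\mathbb{R}^{N}}
\newcommand{\WW}{\mathrm{W}}
\newcommand{\LL}{\mathrm{L}}
\newcommand{\CC}{\mathrm{C}}
\newcommand{\II}{\mathrm{I}}
\newcommand{\Leb}{\mathscr{L}^{n}}
\newcommand{\FF}{\overline{\mathscr{F}}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\mm}{\mathbb{M}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tube}{\mathfrak{t}}
\newcommand{\caps}{\mathfrak{c}}
\DeclareMathOperator{\BV}{BV}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Per}{Per}
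\DeclareMathOperator{\Lip}{Lip}

\begin{document}

\title[The critical exponent for quasiconvex problems]{Regularity for higher order quasiconvex problems\\ at the critical exponent, and its failure beyond}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove partial regularity for minimizers of the relaxation of strongly quasiconvex integrals
$$
u\mapsto\int_{\Omega}F(\nabla^{k}u)\dd x,\qquad u\colon\Omega\subset\Rn\to\RN,
$$
of $(p,q)$ growth, for every order $k$ and all exponents $1\le p\le q\le\frac{np}{n-1}$, except when $(n,p,q)=(2,1,2)$. For $p<n-1$ and $N\ge n$ we show that this range is optimal: beyond it there are smooth integrands whose relaxed minimizers have no regular point. In particular, for linear growth from below and $N\ge n\ge3$, the exact range for partial regularity is $q\le\frac{n}{n-1}$.
\end{abstract}

\maketitle

Since the work of \textsc{Evans} \cite{Evans} it has been known that minimizers of strongly quasiconvex integrals are regular outside a closed null set, provided coercivity and growth are governed by the same exponent. When the coercivity exponent $p$ is smaller than the growth exponent $q$, one follows \textsc{Marcellini} \cite{Marcellini} and minimizes a relaxed functional. The question is then how large $q$ may be before partial regularity is lost. For the integrals
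\begin{equation}\label{eq:I}
\II[u,\Omega]:=\int_{\Omega}F(\nabla^{k}u)\dd x
\end{equation}
and $p=1$, \textsc{Gmeineder \& Kristensen} \cite{GKnote} announced partial regularity for $q<\frac{n}{n-1}$. In \cite{GKpq} they proved it for $k=1$ and $1\le p\le q<\min\{\frac{np}{n-1},p+1\}$. Here we reach the critical exponent $q=\frac{np}{n-1}$, remove the bound $q<p+1$, and show by an example that one cannot in general go further. We begin with the setting.
\bigskip

\noindent
\textbf{The variational problem and minimizing sequences.}
Let $n\ge2$, $N,k\ge1$ and $1\le p\le q<\infty$, and let $\Omega\subset\Rn$ be a bounded Lipschitz domain. We write $\mm$ for the space of symmetric $k$-linear maps from $\Rn$ to $\RN$. All finite dimensional spaces carry euclidean norms, and we read the hypotheses of \cite{GKnote} with this convention. For $t\ge1$ put
$$
E_{t}(z):=(1+|z|^{2})^{t/2}-1 .
$$
This function is convex and doubling. It is comparable to $|z|^{2}$ for $|z|\le1$ and to $|z|^{t}$ for $|z|\ge1$. We consider continuous integrands $F\colon\mm\to\R$ with
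\begin{equation}\label{eq:growth}
|F(z)|\le L(1+|z|)^{q}\qquad\forall z\in\mm
\end{equation}
that are \textit{$p$-strongly quasiconvex}: for each $m>0$ there is $\ell_{m}>0$ such that
\begin{equation}\label{eq:sqc}
\int_{\Rn}\bigl(F(z+\nabla^{k}\varphi)-F(z)\bigr)\dd x\ge\ell_{m}\int_{\Rn}E_{p}(\nabla^{k}\varphi)\dd x
\end{equation}
for $|z|\le m$ and $\varphi\in\CC_{c}^{\infty}(\Rn,\RN)$. By \eqref{eq:growth}, the inequality extends to compactly supported $\varphi\in\WW^{k,q}$. It holds whenever $F-\ell E_{p}$ is quasiconvex for some $\ell>0$, because $E_{p}(z+\xi)-E_{p}(z)-E_{p}'(z)\xi\ge c(m,p)E_{p}(\xi)$ for $|z|\le m$. We do not require $F$ to be bounded below.

Given $g\in\WW^{k,q}(\Rn,\RN)$, let $\WW^{k,q}_{g}:=g+\WW^{k,q}_{0}(\Omega,\RN)$ and
$$
\FF_{g}[u]:=\inf\Bigl\{\liminf_{j\to\infty}\II[u_{j},\Omega]\colon\ u_{j}\in\WW^{k,q}_{g},\ u_{j}\to u\text{ in }\LL^{1}(\Omega,\RN)\Bigr\}.
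$$
We may assume that $g$ has compact support. Extending $u\in\WW^{k,q}_{g}$ by $g$ and using \eqref{eq:sqc} at $z=0$ gives
\begin{equation}\label{eq:coercive}
\ell_{1}\int_{\Omega}E_{p}(\nabla^{k}u)\dd x\le\II[u,\Omega]+C(g).
\end{equation}
So $\LL^{1}$ convergence in the definition can be replaced by weak$^{*}$ convergence in $\BV^{k}$ if $p=1$, and by weak convergence in $\WW^{k,p}$ if $p>1$. Up to an additive constant, $\FF_{g}$ is therefore the relaxed functional of \cite{GKnote,GKpq}.

We shall work with sequences rather than with $\FF_{g}$. As in the theory of minimal boundaries, define the \textit{deviation from minimality} of $u\in\WW^{k,q}(U,\RN)$ on a bounded open set $U$ by
$$
\dev(u,U):=\II[u,U]-\inf\bigl\{\II[u+\varphi,U]\colon\varphi\in\WW^{k,q}_{0}(U,\RN)\bigr\}.
$$
We call $(u_{j})\subset\WW^{k,q}_{\mathrm{loc}}(\Omega,\RN)$ \textit{locally minimizing} if, for each open $U\Subset\Omega$, it is bounded in $\WW^{k,p}(U,\RN)$ and $\dev(u_{j},U)\to0$.

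\begin{proposition}\label{prop:seq}
Assume \eqref{eq:growth} and \eqref{eq:sqc}. Then $\FF_{g}$ has minimizers, and they are precisely the $\LL^{1}$ limits of minimizing sequences for $\II[\cdot,\Omega]$ in $\WW^{k,q}_{g}$. If $\FF_{g}[\bar u]<\infty$ and $\bar u$ minimizes $\FF_{g}$ with respect to compactly supported variations, then $\bar u$ is the $\LL^{1}$ limit of a locally minimizing sequence.
\end{proposition}

\begin{proof}
By a diagonal argument, the infimum defining $\FF_{g}[u]$ is attained when it is finite. Hence $\FF_{g}[u]\ge\inf_{\WW^{k,q}_{g}}\II[\cdot,\Omega]$, with equality exactly at limits of minimizing sequences. Such limits exist by \eqref{eq:coercive}. For the last claim take $u_{j}\in\WW^{k,q}_{g}$ with $u_{j}\to\bar u$ and $\II[u_{j},\Omega]\to\FF_{g}[\bar u]$. If $\dev(u_{j},U)>c>0$ along a subsequence, we can lower the energies by $c$ by changing the maps in $U$. By \eqref{eq:coercive}, the new maps subconverge to a map $u$ with $u=\bar u$ off $U$ and $\FF_{g}[u]\le\FF_{g}[\bar u]-c$, a contradiction.
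\end{proof}
\medskip

\noindent
\textbf{Regularity of minimizers.}
For a map $u$ of class $\BV^{k}$ we write $D^{k}u=\nabla^{k}u\,\Leb+D^{k}_{s}u$ and
$$
\int_{U}E_{p}(D^{k}u-z):=\int_{U}E_{p}(\nabla^{k}u-z)\dd x+|D^{k}_{s}u|(U).
$$
When $p>1$ this is only applied to Sobolev maps, for which the last term vanishes. We abbreviate $|U|=\Leb(U)$, $\fint_{U}=|U|^{-1}\int_{U}$ and $(v)_{U}=\fint_{U}v$.

\begin{theorem}\label{thm:main}
Assume that
\begin{itemize}
\item[(H1)] $F$ is $\CC^{2}$,
\item[(H2)] $F$ satisfies \eqref{eq:growth}, where $1\le p\le q\le\frac{np}{n-1}$ and $(n,p,q)\ne(2,1,2)$,
\item[(H3)] $F$ is $p$-strongly quasiconvex.
\end{itemize}
For each $m>0$ there is $\varepsilon_{m}>0$, depending only on $m,F,n,N,k,p,q$, such that the following holds. Let $\bar u$ be the $\LL^{1}_{\mathrm{loc}}$ limit of a locally minimizing sequence $(u_{j})$; for instance, $\bar u$ may be any minimizer of $\FF_{g}$.
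\begin{itemize}
\item[(a)] If $B=B_{r}(x_{0})\subset\Omega$, $|z|\le m$ and
\begin{equation}\label{eq:small}
\liminf_{j\to\infty}\fint_{B}E_{p}(\nabla^{k}u_{j}-z)\dd x<\varepsilon_{m},
\end{equation}
then $\bar u$ is $\CC^{k,\alpha}_{\mathrm{loc}}$ on $B_{r/2}(x_{0})$ for all $\alpha<1$.
\item[(b)] If $F(z)=o(|z|^{np/(n-1)})$ as $|z|\to\infty$, then \eqref{eq:small} can be replaced by
$$
\fint_{B}E_{p}(D^{k}\bar u-z)<\varepsilon_{m}.
$$
\item[(c)] In the whole range {\rm(H2)} there is a relatively closed set $\Sigma_{\bar u}\subset\Omega$ with $|\Sigma_{\bar u}|=0$ such that $\bar u$ is $\CC^{k,\alpha}_{\mathrm{loc}}$ on $\Omega\setminus\Sigma_{\bar u}$ for all $\alpha<1$.
\end{itemize}
In these statements $\CC^{k,\alpha}$ can be replaced by $\CC^{k+1,\alpha}$ if $F$ is $\CC^{2,1}_{\mathrm{loc}}$, and by $\CC^{\infty}$ if $F$ is $\CC^{\infty}$.
\end{theorem}

Immediately above the critical exponent, the regular set can be empty.

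\begin{theorem}\label{thm:sharp}
Let $N\ge n\ge3$, $k\ge1$ and $1\le p<n-1$, and let $\Omega$ be the unit ball. For every $q>\frac{np}{n-1}$ sufficiently close to $\frac{np}{n-1}$ there are $F\in\CC^{\infty}(\mm)$ and $g\in\WW^{k,q}(\Rn,\RN)$, with $g$ smooth in $\Omega$, such that
\begin{itemize}
\item[(i)] $E_{p}(z)\le F(z)\le L(1+|z|)^{q}$ for some $L$, and $F-E_{p}$ is quasiconvex;
\item[(ii)] for every minimizer $\bar u$ of $\FF_{g}$, the map $\nabla^{k-1}\bar u$ is essentially unbounded on every ball in $\Omega$.
\end{itemize}
\end{theorem}

In this example, a minimizing sequence in $g+\CC_{c}^{\infty}(\Omega,\RN)$ is also locally minimizing for every larger value of $q$. Thus, for these $n,N,p$, the conclusion of Theorem \ref{thm:main}(c) fails for \textit{all} $q>\frac{np}{n-1}$.

The theorem announced in \cite{GKnote} is the case $p=1$, $q<\frac{n}{n-1}$ of Theorem \ref{thm:main}(b),(c), with $z=(D^{k}\bar u)_{B}$. The closest earlier result is \cite{GKpq}, which already allows integrands unbounded below, and which is to our knowledge the best available for general quasiconvex integrands. Compared with it, Theorem \ref{thm:main} adds the critical exponent, the exponents $q\ge p+1$ and the orders $k\ge2$. Before that, \textsc{Schmidt} \cite{Schmidt} had treated relaxed minimizers for $k=1$ and $1<p\le q<p+\frac{\min\{2,p\}}{2n}$, and the case $k=p=q=1$ is in \cite{GKBV}. For higher order problems see \textsc{Schemm} \cite{Schemm} and, for linear growth, \textsc{Irving, Li \& Rai\c{t}\u{a}} \cite{ILR}. Convex integrands with controlled second derivatives admit larger ratios $q/p$, see \textsc{Sch\"affner} \cite{Schaeffner} and \textsc{Beck, Gmeineder \& Sch\"affner} \cite{BGS}.

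At $q=\frac{np}{n-1}$ the relaxed energy need not be subadditive as a set function, by an example of \textsc{Acerbi \& Dal Maso} \cite{ADM}. Theorem \ref{thm:main} shows that this is no obstacle to partial regularity. The unbounded minimizer of \textsc{Giaquinta} \cite{Giaquinta}, and the related examples of Marcellini, are singular only on a line, so they do not contradict partial regularity. Our example uses thin tubes that carry a Jacobian at little cost. This mechanism comes from the counterexamples to subadditivity and lower semicontinuity in \cite{ADM} and \textsc{Mal\'y} \cite{Maly}, where $q=n$. We combine it with \textsc{Zhang}'s construction \cite{Zhang} of quasiconvex functions of linear growth.

Three questions are not settled here: the case $(n,p,q)=(2,1,2)$; optimality of the range when $p\ge n-1$ or $N<n$; and whether (b) holds without its additional growth assumption.

The proof of Theorem \ref{thm:main} follows the scheme of \cite{Evans}. As in \textsc{Fonseca \& Mal\'y} \cite{FM}, \textsc{Kristensen} \cite{Kristensen} and \cite{Schmidt,GKpq}, cut-off functions are replaced by an extension from well chosen surfaces that improves integrability. At the critical exponent the error made on a single sphere need not be small. We therefore cut along surfaces assembled from the faces of many small cubes, each chosen separately. We also do so around all cells of a fine grid at once. This gives the linearized equation without any estimate on $F'(\nabla^{k}u_{j})$, which is why $q<p+1$ is not needed.
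\bigskip

\noindent
\textbf{An extension operator at the critical exponent.}
Until the proof of Theorem \ref{thm:main} is complete we assume (H1)--(H3). We put $s:=\frac{np}{n-1}$ if $(n,p)\neq(2,1)$, and otherwise we fix $s\in(q,2)$. Thus $p<s$ and $q\le s$, and
\begin{equation}\label{eq:s}
1<s<2\quad\text{and}\quad(n-1)(s-1)\le1\qquad\text{if }p=1.
\end{equation}
Constants may depend on $n,N,k,p,q,s$ without mention. We omit target spaces from the notation.

We use the Lipschitz truncation in the following standard form (see \cite{AF} and \cite[\S6.6]{EG}). If $U$ is a cube or $\Rn$, $v\in\WW^{1,1}(U)$ and $\lambda>0$, then there is a Lipschitz map $v_{\lambda}$ on $U$ with
\begin{equation}\label{eq:trunc}
|\nabla v_{\lambda}|\le C\lambda,\qquad|\{v\ne v_{\lambda}\}|\le\frac{C}{\lambda}\int_{\{|\nabla v|>\lambda\}}|\nabla v|\dd x .
\end{equation}
It is obtained by extending $v$ from the set where the maximal function of $\one_{U}|\nabla v|$ is at most $2\lambda$. In particular, if $U=\Rn$ and $v$ has compact support, then so does $v_{\lambda}$.

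Dyadic cubes are closed. For a cube $Q$ we denote by $l_{Q}$ its side length and by $tQ$ its concentric dilate, and we put $Q^{*}:=\frac98Q$ and $\widehat Q:=14nQ$. We write $Q\sim\Gamma$ if $\dist(Q,\Gamma)\le4\sqrt n\,l_{Q}$, and we set
$$
o_{Q}(v):=\frac{1}{l_{Q}}\fint_{Q^{*}}|v-(v)_{Q^{*}}|\dd x .
$$
Poincar\'e's inequality gives $o_{Q}(v)\le C|Dv|(Q^{*})/|Q|$.

\begin{lemma}\label{lem:slice}
Let $v\in\WW^{1,p}(\Rn)$ vanish outside a cube of side $28n$. For $t\in\R$ let
$$
S_{v}(t):=\Bigl(\sum|Q|\,o_{Q}(v)^{s}\Bigr)^{1/s},
$$
the sum being over all dyadic $Q$ with $l_{Q}\le1$ and $Q\sim\{x_{n}=t\}$. Then $\|S_{v}\|_{\LL^{p}(\R)}\le C\|\nabla v\|_{\LL^{p}(\Rn)}$.
\end{lemma}

\begin{proof}
\textit{The case $p>1$.} Let $f$ be the maximal function of $|\nabla v|$. Fix $t$ with $f_{t}:=f(\cdot,t)\in\LL^{p}(\R^{n-1})$, and put $\mu(\lambda):=\mathscr L^{n-1}(\{f_{t}>\lambda\})$. If $Q$ occurs in the sum and $Q'$ is its projection to $\R^{n-1}$, then $o_{Q}(v)\le C_{0}\inf_{Q'}f_{t}$. Each $Q'$ arises from boundedly many $Q$. The cubes of side $l$ with $o_{Q}(v)>C_{0}\lambda$ therefore have total volume at most $Cl\mu(\lambda)$, and there are none unless $l^{n-1}\le\mu(\lambda)$. Summing over $l$ and using $\mu(\lambda)\le\lambda^{-p}\|f_{t}\|_{p}^{p}$, we obtain
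$$
S_{v}(t)^{s}\le C\int_{0}^{\infty}\lambda^{s-1}\mu(\lambda)^{\frac{n}{n-1}}\dd\lambda
\le C\|f_{t}\|_{p}^{\frac{p}{n-1}}\int_{0}^{\infty}\lambda^{p-1}\mu(\lambda)\dd\lambda\le C\|f_{t}\|_{p}^{s}.
$$
The maximal theorem now gives the claim.

\textit{The case $p=1$.} We use the classical reduction by the coarea formula and boxing; compare the atomic decomposition of \textsc{Spector, Stockdale \& Stolyarov} \cite{SSS}. We may assume that $v$ is scalar and nonnegative, so that $v=\int_{0}^{\infty}\one_{\{v>\lambda\}}\dd\lambda$. By Minkowski's inequality and the coarea formula, it suffices to prove $\|S_{\one_{A}}\|_{1}\le C\Per(A)$ for sets $A$ of finite perimeter with $|A|\le C$.

The maximal dyadic cubes $R$ with $|A\cap R|>2^{-n-1}|R|$ cover almost all of $A$. They satisfy $|A\cap R|\le\frac12|R|$ and $l_{R}\le C$. By the relative isoperimetric inequality,
$$
\sigma_{R}:=\Per(A\cap R)+l_{R}^{n-1}\le C\Per(A,\operatorname{int}R),
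$$
whence $\sum_{R}\sigma_{R}\le C\Per(A)$. It thus suffices to prove $\|S_{v}\|_{1}\le C\sigma_{R}$ for $v=\one_{A\cap R}$.

Put $\rho:=l_{R}$. Let $S_{v,l}$ be defined like $S_{v}$, but with cubes of side $l$ only, so that $S_{v}\le\sum_{l}S_{v,l}$. If $l\ge\rho$, then boundedly many cubes of side $l$ have $o_{Q}(v)\ne0$, and for these $o_{Q}(v)\le C\rho^{n}l^{-n-1}$. Moreover, $S_{v,l}$ vanishes outside an interval of length $Cl$. Hence
$$
\|S_{v,l}\|_{1}\le C\rho^{n}l^{n/s-n}.
$$
If $l<\rho$, we use $o_{Q}(v)\le C/l$ and $|Q|o_{Q}(v)\le C|Dv|(Q^{*})$ to get
$$
\int_{\R}S_{v,l}^{s}\dd t\le Cl\sum_{l_{Q}=l}|Q|\,o_{Q}(v)^{s}\le Cl^{2-s}\sigma_{R}.
$$
Now $S_{v,l}$ vanishes outside an interval of length $C\rho$, so $\|S_{v,l}\|_{1}\le C\rho^{1-1/s}l^{2/s-1}\sigma_{R}^{1/s}$. Since $1<s<2$, both bounds can be summed over dyadic $l$. As $\rho^{n}\le\rho\sigma_{R}$, the result is $\|S_{v}\|_{1}\le C(\rho\sigma_{R})^{1/s}$. Finally, $\rho\le C\rho^{(n-1)(s-1)}\le C\sigma_{R}^{s-1}$ by \eqref{eq:s}.
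\end{proof}

We need a local version that only sees large oscillations. Let $K$ be a constant such that $o_{Q}(v_{1})\le K$ for every truncation $v_{1}$ at level $\lambda=1$ in \eqref{eq:trunc} and all $Q^{*}\subset U$. For a dyadic cube $R$ and $1<t<2$ put
$$
T_{R}(v,t):=\sum|Q|\,(o_{Q}(v)-K)_{+}^{s},
$$
the sum being over all dyadic $Q$ with $l_{Q}\le l_{R}$ and $Q\sim\partial(tR)$. All these cubes satisfy $Q^{*}\subset\widehat R$.

\begin{lemma}\label{lem:faces}
Let $v$ be of class $\WW^{1,p}$, or of class $\BV$ if $p=1$, near $\widehat R$. Then
$$
\int_{1}^{2}\Bigl(\frac{T_{R}(v,t)}{|R|}\Bigr)^{p/s}\dd t\le C\fint_{\widehat R}E_{p}(Dv).
$$
\end{lemma}

\begin{proof}
By scaling we may take $l_{R}=1$. By mollification and Fatou's lemma we may assume $v\in\WW^{1,p}$. Let $v_{1}$ be the truncation of $v$ on $\widehat R$ at level $1$. By \eqref{eq:trunc},
$$
\int_{\widehat R}|\nabla(v-v_{1})|^{p}\dd x\le C\int_{\widehat R\cap\{|\nabla v|>1\}}|\nabla v|^{p}\dd x\le C\int_{\widehat R}E_{p}(\nabla v)\dd x .
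$$
Extend $v-v_{1}-(v-v_{1})_{\widehat R}$ to a map $v'$ supported in $2\widehat R$ such that $\|\nabla v'\|_{p}^{p}$ obeys the same bound. Then $(o_{Q}(v)-K)_{+}\le o_{Q}(v')$ whenever $Q^{*}\subset\widehat R$. Now apply Lemma \ref{lem:slice} to $v'$, once for each of the $2n$ faces of $tR$.
\end{proof}

Let $\mathcal K$ be a finite nonempty family of dyadic cubes of side $\delta$. Given numbers $t_{R}\in(1,2)$, put
$$
\Gamma:=\bigcup_{R\in\mathcal K}\partial(t_{R}R).
$$
Take a Whitney decomposition $\mathcal W$ of $\Rn\setminus\Gamma$ as in \cite[Ch.~VI, \S1]{Stein}. Its cubes are dyadic and satisfy $\sqrt n\,l_{Q}\le\dist(Q,\Gamma)\le4\sqrt n\,l_{Q}$. The side lengths of touching cubes differ by a factor at most $4$, and $Q^{*}$ meets only cubes that touch $Q$. There is a smooth partition of unity $(\psi_{Q})$ on $\Rn\setminus\Gamma$ with $\psi_{Q}$ supported in $Q^{*}$ and $|\nabla^{i}\psi_{Q}|\le Cl_{Q}^{-i}$ for $i\le k$.

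Let $U$ be an open set containing $\widehat R$ for all $R\in\mathcal K$, and let $w\in\LL^{1}(U)$. If $Q\in\mathcal W$ and $l_{Q}\le\delta$, then $Q\sim\partial(t_{R}R)$ and $Q^{*}\subset\widehat R$ for some $R\in\mathcal K$. In this case let $P_{Q}$ be the polynomial of degree at most $k-1$ such that $w-P_{Q}$ is orthogonal on $Q^{*}$ to all such polynomials. If $l_{Q}>\delta$, put $P_{Q}:=0$. Define
$$
Hw:=\sum_{Q\in\mathcal W}\psi_{Q}P_{Q}.
$$
This map is smooth off $\Gamma$ and vanishes outside $\bigcup_{R\in\mathcal K}\widehat R$.

\begin{lemma}\label{lem:ext}
Let $w\in\WW^{k,p}(U)$, or $w\in\BV^{k}(U)$ if $p=1$. Put $h:=Hw$ and $v:=\nabla^{k-1}w$. Then
\begin{equation}\label{eq:ext}
\int_{\Rn\setminus\Gamma}E_{s}(\nabla^{k}h)\dd x\le C\sum_{R\in\mathcal K}\Bigl[\int_{\widehat R}E_{p}(D^{k}w)+T_{R}(v,t_{R})+|R|\,E_{s}\Bigl(\delta^{-k}\fint_{\widehat R}|w|\dd x\Bigr)\Bigr].
\end{equation}
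If $w\in\WW^{k,q}(U)$, then $h\in\WW^{k,q}(\Rn)$. In that case, for each Borel set $A\Subset U$ with $\partial A\subset\Gamma$, the map $\one_{A}(w-h)$ belongs to $\WW^{k,q}(\Rn)$ and has $k$-th derivative $\one_{A}\nabla^{k}(w-h)$.
\end{lemma}

\begin{proof}
For $Q\in\mathcal W$ put
$$
\beta_{Q}:=\begin{cases}o_{Q}(v)&\text{if }l_{Q}<\delta/4,\\ o_{Q}(v)+\delta^{-k}\fint_{Q^{*}}|w|\dd x&\text{if }\delta/4\le l_{Q}\le\delta,\\ 0&\text{if }l_{Q}>\delta.\end{cases}
$$
For $l_{Q}\le\delta$ we have $\fint_{Q^{*}}|P_{Q}|\le C\fint_{Q^{*}}|w|$ and, by Poincar\'e's inequality, $\fint_{Q^{*}}|w-P_{Q}|\le Cl_{Q}^{k}o_{Q}(v)$. If $Q'$ touches $Q$, then $Q^{*}\cap(Q')^{*}$ contains a cube of side $cl_{Q}$. By equivalence of norms on polynomials,
$$
\sup_{Q}|\nabla^{i}(P_{Q'}-P_{Q})|\le Cl_{Q}^{k-i}(\beta_{Q}+\beta_{Q'}),\qquad0\le i\le k.
$$
On $Q$ we have $\nabla^{k}h=\sum_{Q'}\nabla^{k}\bigl(\psi_{Q'}(P_{Q'}-P_{Q})\bigr)$, with $Q'$ ranging over the cubes touching $Q$. So the left side of \eqref{eq:ext} is at most $C\sum_{Q}|Q|E_{s}(\beta_{Q})$. Now $E_{s}(a)\le CE_{p}(a)+C(a-K)_{+}^{s}$ for $a\ge0$, and Jensen's inequality gives $|Q|E_{p}(o_{Q}(v))\le C\int_{Q^{*}}E_{p}(D^{k}w)$. Since the $Q^{*}$ have bounded overlap, \eqref{eq:ext} follows.

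Let $w\in\WW^{k,q}(U)$ and $d:=\dist(\cdot,\Gamma)$. On a cube $Q\in\mathcal W$ with $l_{Q}\le\delta/4$ we have $w-h=\sum_{Q'}\psi_{Q'}(w-P_{Q'})$, and hence
$$
\|\nabla^{i}(w-h)\|_{\LL^{q}(Q)}\le Cl_{Q}^{k-i}\sum_{Q'}\|\nabla^{k}w\|_{\LL^{q}((Q')^{*})}.
$$
Thus $d^{i-k}\nabla^{i}(w-h)$ is in $\LL^{q}$ near $\Gamma$ for $0\le i\le k$. Take smooth $\chi_{\varepsilon}$ equal to $0$ on $\{d<\varepsilon\}$ and to $1$ on $\{d>2\varepsilon\}$, with $|\nabla^{i}\chi_{\varepsilon}|\le C\varepsilon^{-i}$. In the Leibniz expansions of the derivatives of $\chi_{\varepsilon}(w-h)$ up to order $k$, all terms containing a derivative of $\chi_{\varepsilon}$ tend to zero in $\LL^{q}$. As $|\Gamma|=0$, it follows that $w-h$ is of class $\WW^{k,q}$ near $\Gamma$. The function $\one_{A}\chi_{\varepsilon}$ is also smooth, and the same argument gives the last assertion.
\end{proof}
\medskip

\noindent
\textbf{A comparison inequality.}
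From now on constants may also depend on $F$ and $m$. Put $F_{z}(\xi):=F(z+\xi)-F(z)-F'(z)\xi$. By (H1) and (H2),
\begin{equation}\label{eq:Fz}
|F_{z}(\xi)|\le CE_{s}(\xi)\qquad\text{for }|z|\le m,\ \xi\in\mm.
\end{equation}
Quasiconvexity will be used as follows. Let $u,\tilde u$ be of class $\WW^{k,q}$ near the closure of a bounded Borel set $A$. Suppose that $\one_{A}(u-\tilde u)\in\WW^{k,q}(\Rn)$, with $k$-th derivative $\one_{A}\nabla^{k}(u-\tilde u)$. Suppose also that $\nabla^{k}\tilde u=z+\nabla^{k}\zeta$ a.e.\ on $A$, where $|z|\le m$ and $\zeta\in\WW^{k,q}(\Rn)$ has compact support. Testing \eqref{eq:sqc} with $\zeta+\one_{A}(u-\tilde u)$ and using $\int\nabla^{k}\zeta=0$, we get
\begin{equation}\label{eq:glue}
\ell_{m}\int_{A}E_{p}(\nabla^{k}u-z)\dd x\le\II[u,A]-\II[\tilde u,A]+\int_{\Rn}F_{z}(\nabla^{k}\zeta)\dd x .
\end{equation}

The next result serves both as a Caccioppoli inequality and as a substitute for the Euler--Lagrange equation. We write $B_{r}=B_{r}(0)$ and
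$$
\omega_{b}(\rho):=\sup_{|y|\le3\sqrt n\rho}\int_{B_{3/4}}|\nabla^{k}b(x+y)-\nabla^{k}b(x)|^{2}\dd x .
$$

\begin{proposition}\label{prop:comp}
Let $u\in\WW^{k,q}(B_{1})$, $b\in\CC^{k}(\overline{B_{1}})$ and $\varphi\in\CC_{c}^{\infty}(B_{1/2})$, with $|\nabla^{k}b|\le m$ and $|\nabla^{k}\varphi|\le m$. Let $\rho\le\frac1{16n}$ and $\delta\le\frac{\rho}{32n}$ be powers of $2$. Put $w:=u-b$ and
$$
X:=\frac{\delta}{\rho}\sum_{R}|R|\bigl(e_{R}+e_{R}^{s/p}\bigr)+E_{s}\bigl(\delta^{-k-n}\|w\|_{\LL^{1}(B_{1})}\bigr),\qquad e_{R}:=\fint_{\widehat R}E_{p}(\nabla^{k}w)\dd x,
$$
the sum being over all dyadic cubes $R$ of side $\delta$ with $\widehat R\subset B_{1}$. Then
\begin{equation}\label{eq:comp}
\begin{split}
c\int_{B_{1/2}}E_{p}(\nabla^{k}w)\dd x\le{}&\II[b+\varphi,B_{1}]-\II[b,B_{1}]+\dev(u,B_{1})\\
&+C\bigl(\omega_{b}(\rho)+X+X^{1/2}\|\nabla^{k}\varphi\|_{2}\bigr),
\end{split}
\end{equation}
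where $c,C>0$ are independent of $u,b,\varphi,\rho,\delta$.
\end{proposition}

\begin{proof}
\textit{Step 1: Choice of the cuts.} For $i\in\{0,\dots,\rho/\delta-1\}$ consider the grid of open cubes of side $\rho$ with vertices in $\rho\mathbb Z^{n}+i\delta(1,\dots,1)$. Let $D_{1},\dots,D_{M}$ be its cells that meet $B_{1/2}$; then $3D_{l}\subset B_{3/4}$. Let $\mathcal K_{l}$ be the family of dyadic cubes of side $\delta$ that meet $\partial D_{l}$, and let $\mathcal K:=\bigcup_{l}\mathcal K_{l}$. If $R\in\mathcal K_{l}$, then $\widehat R\subset2D_{l}$, and $\widehat R$ meets none of the cubes $\frac12D_{l'}$.

A given dyadic cube belongs to $\mathcal K$ for at most $2n$ values of $i$. So we can fix $i$ such that
$$
\sum_{R\in\mathcal K}|R|\bigl(e_{R}+e_{R}^{s/p}\bigr)\le2nX.
$$
For each $R\in\mathcal K$ use Lemma \ref{lem:faces} to choose $t_{R}$ with $T_{R}(\nabla^{k-1}w,t_{R})\le C|R|e_{R}^{s/p}$. By Lemma \ref{lem:ext}, the map $h:=Hw$ satisfies
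\begin{equation}\label{eq:hX}
\int_{\Rn}E_{s}(\nabla^{k}h)\dd x\le CX,\qquad h=0\ \text{ on each }\tfrac12D_{l}.
\end{equation}
The open set $D_{l}':=D_{l}\cup\bigcup_{R\in\mathcal K_{l}}\operatorname{int}(t_{R}R)$ contains $\overline{D_{l}}$, so its boundary lies in $\Gamma$. The sets $A_{l}:=D_{l}'\setminus\bigcup_{l'<l}D_{l'}'$ are disjoint, and satisfy $\partial A_{l}\subset\Gamma$ and $A_{l}\subset2D_{l}$. Their union $A$ contains $B_{1/2}$, and $\partial A\subset\Gamma$.

\textit{Step 2: Quasiconvexity in each cell.} Let $a_{l}$ be the polynomial of degree at most $k$ such that all derivatives of $b-a_{l}$ of orders $0,\dots,k$ have mean zero on $3D_{l}$. Then $z_{l}:=\nabla^{k}a_{l}=(\nabla^{k}b)_{3D_{l}}$. Take $\eta_{l}\in\CC_{c}^{\infty}(3D_{l})$ with $\eta_{l}=1$ on $2D_{l}$ and $|\nabla^{j}\eta_{l}|\le C\rho^{-j}$ for $j\le k$, and put $\zeta_{l}:=\eta_{l}(b-a_{l}+h)$.

If $f$ has mean zero on $3D_{l}$ or on $\frac12D_{l}$, then $|f(x)|\le C\int_{3D_{l}}|\nabla f(y)||x-y|^{1-n}\dd y$ a.e.\ on $3D_{l}$. Jensen's inequality then gives $\int_{3D_{l}}E_{s}(f/\rho)\le C\int_{3D_{l}}E_{s}(\nabla f)$. We apply this repeatedly to the rescaled derivatives of $b-a_{l}$ and of $h$, and find
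$$
\sum_{l}\int_{\Rn}E_{s}(\nabla^{k}\zeta_{l})\dd x\le C\sum_{l}\int_{3D_{l}}\bigl(|\nabla^{k}b-z_{l}|^{2}+E_{s}(\nabla^{k}h)\bigr)\dd x\le C(\omega_{b}(\rho)+X).
$$
By Lemma \ref{lem:ext}, inequality \eqref{eq:glue} applies to $A_{l}$, $\tilde u=b+h$, $z_{l}$ and $\zeta_{l}$. We sum over $l$, and use \eqref{eq:Fz} and $E_{p}(\nabla^{k}w)\le CE_{p}(\nabla^{k}u-z_{l})+C|\nabla^{k}b-z_{l}|^{2}$. This yields
\begin{equation}\label{eq:lower}
c\int_{B_{1/2}}E_{p}(\nabla^{k}w)\dd x\le\II[u,A]-\II[b+h,A]+C(\omega_{b}(\rho)+X).
\end{equation}

\textit{Step 3: Minimality.} Comparing $u$ with $u-\one_{A}(w-h)+\varphi$ gives
$$
\II[u,A]\le\II[b+h+\varphi,A]+\dev(u,B_{1}).
$$
For $|y|,|y'|\le m$, the quantity $|F(y+y'+\xi)-F(y+\xi)-F(y+y')+F(y)|$ is at most $C|\xi||y'|$ if $|\xi|\le1$, and at most $CE_{s}(\xi)$ if $|\xi|>1$. Hence, by \eqref{eq:hX} and the Cauchy--Schwarz inequality,
$$
\II[b+h+\varphi,A]-\II[b+h,A]\le\II[b+\varphi,B_{1}]-\II[b,B_{1}]+C\bigl(X+X^{1/2}\|\nabla^{k}\varphi\|_{2}\bigr).
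$$
Inserting the last two displays in \eqref{eq:lower} proves \eqref{eq:comp}.
\end{proof}
\medskip

\noindent
\textbf{Excess decay and the proof of Theorem \ref{thm:main}.}
Testing \eqref{eq:sqc} with $t\psi$ and letting $t\to0$ gives
\begin{equation}\label{eq:LH}
\int_{\Rn}F''(z)[\nabla^{k}\psi,\nabla^{k}\psi]\dd x\ge\ell_{m}\int_{\Rn}|\nabla^{k}\psi|^{2}\dd x\qquad\text{for }|z|\le m,\ \psi\in\CC_{c}^{\infty}(\Rn).
\end{equation}
So $F''(z)$ satisfies the Legendre--Hadamard condition, uniformly for $|z|\le m$.

\begin{lemma}\label{lem:decay}
For each $m>0$ there is $C_{*}$ such that for each $\tau\in(0,\frac14)$ there is $\varepsilon>0$ with the following property. Let $u\in\WW^{k,q}(B_{1})$, $|z|\le m$ and $0<\lambda\le\varepsilon$ satisfy
$$
\fint_{B_{1}}E_{p}(\nabla^{k}u-z)\dd x\le\lambda^{2},\qquad\dev(u,B_{1})\le\varepsilon\lambda^{2}.
$$
Then there is $z'$ with $|z'-z|\le C_{*}\lambda$ and $\fint_{B_{\tau}}E_{p}(\nabla^{k}u-z')\dd x\le C_{*}\tau^{2}\lambda^{2}$.
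\end{lemma}

\begin{proof}
Suppose that, for some $C_{*}$ and $\tau$, the assertion fails for $\varepsilon=1/j$ and $u_{j},z_{j},\lambda_{j}$. Let $a_{j}$ be the polynomial with $\nabla^{k}a_{j}=z_{j}$ and $\int_{B_{1}}\nabla^{i}(u_{j}-a_{j})=0$ for $i<k$, and put $v_{j}:=(u_{j}-a_{j})/\lambda_{j}$. The restriction of $\nabla^{k}v_{j}$ to $\{\lambda_{j}|\nabla^{k}v_{j}|\le1\}$ is bounded in $\LL^{2}$, and the remainder has $\LL^{1}$ norm at most $C\lambda_{j}$. So, along a subsequence, $z_{j}\to z$ and $v_{j}\to v$ in $\LL^{1}(B_{1})$, where $\|v\|_{\WW^{k,2}(B_{1})}\le C$.

Let $\psi\in\CC_{c}^{\infty}(B_{1/2})$, and let $\tilde v\in\CC^{\infty}(\overline{B_{1}})$ satisfy $\|\tilde v-v\|_{\WW^{k,2}}\le1$. For large $j$ we apply Proposition \ref{prop:comp}, with $m+1$ in place of $m$, to $u_{j}$, $b=a_{j}+\lambda_{j}\tilde v$ and $\varphi=\lambda_{j}\psi$. Here $w=\lambda_{j}(v_{j}-\tilde v)$ and $\int_{B_{1}}E_{p}(\nabla^{k}w)\le C\lambda_{j}^{2}$. For fixed $\delta$ all $e_{R}$ tend to zero, and therefore
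$$
\limsup_{j\to\infty}\lambda_{j}^{-2}X\le CY,\qquad Y:=\frac{\delta}{\rho}+\delta^{-2k-2n}\|v-\tilde v\|_{\LL^{1}(B_{1})}^{2}.
$$
Put $J[f]:=\frac12\int_{B_{1}}F''(z)[\nabla^{k}f,\nabla^{k}f]\dd x$ and
$$
\Delta(\tilde v):=\limsup_{j\to\infty}\lambda_{j}^{-2}\int_{B_{1/2}}E_{p}\bigl(\lambda_{j}\nabla^{k}(v_{j}-\tilde v)\bigr)\dd x .
$$
Dividing \eqref{eq:comp} by $\lambda_{j}^{2}$ and using Taylor's formula, we obtain
$$
c\,\Delta(\tilde v)\le J[\tilde v+\psi]-J[\tilde v]+C\bigl(\omega_{\tilde v}(\rho)+Y+Y^{1/2}\|\nabla^{k}\psi\|_{2}\bigr).
$$
Let first $\tilde v\to v$ in $\WW^{k,2}(B_{1})$, then $\delta\to0$, then $\rho\to0$. This gives
$$
0\le c\limsup_{\tilde v\to v}\Delta(\tilde v)\le J[v+\psi]-J[v].
$$
Taking $\psi=0$ shows that $\Delta(\tilde v)\to0$ as $\tilde v\to v$. Since $\psi$ is arbitrary, $v$ solves in $B_{1/2}$ the constant coefficient system associated with $J$. By \eqref{eq:LH} and the interior estimates for such systems, $|\nabla^{k}v|+|\nabla^{k+1}v|\le C$ on $B_{1/4}$.

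Put $z_{j}':=z_{j}+\lambda_{j}\nabla^{k}v(0)$. Then $|z_{j}'-z_{j}|\le C\lambda_{j}$ and
$$
\limsup_{j\to\infty}\lambda_{j}^{-2}\int_{B_{\tau}}E_{p}(\nabla^{k}u_{j}-z_{j}')\dd x\le C\Delta(\tilde v)+C\int_{B_{\tau}}|\nabla^{k}\tilde v-\nabla^{k}v(0)|^{2}\dd x .
$$
Letting $\tilde v\to v$ bounds the left side by $C\tau^{n+2}$. These constants do not depend on $\tau$ or $C_{*}$, so we have a contradiction if $C_{*}$ is large enough.
\end{proof}

We transfer these results to a ball $B_{r}(x)$ by the rescaling $u\mapsto r^{-k}u(x+r\,\cdot)$, which multiplies the deviation by $r^{-n}$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
\textit{Part} (a). Fix $\alpha\in(0,1)$. Take $C_{*}$ from Lemma \ref{lem:decay} for $m+1$, then $\tau<\frac14$ with $C_{*}\tau^{2}\le\tau^{2\alpha}$, and then the corresponding $\varepsilon$. Choose $0<\lambda_{0}\le\min\{\varepsilon,1\}$ with $C_{*}\lambda_{0}\le1-\tau^{\alpha}$, and put $\varepsilon_{m,\alpha}:=2^{-n}\lambda_{0}^{2}$. Assume \eqref{eq:small} with $\varepsilon_{m,\alpha}$ on the right, and pass to a subsequence along which the inequality holds for every $j$.

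Let $x\in B_{r/2}(x_{0})$, $r_{i}:=\tau^{i}r/2$ and $\lambda_{i}:=\tau^{\alpha i}\lambda_{0}$. For each fixed $i$ we have $\dev(u_{j},B_{r_{i}}(x))\to0$. Starting from $z_{0,j}=z$, Lemma \ref{lem:decay} and induction give, for each $i$ and all sufficiently large $j$, a tensor $z_{i,j}$ with
$$
|z_{i,j}|\le m+C_{*}\sum_{i'<i}\lambda_{i'}\le m+1,\qquad\fint_{B_{r_{i}}(x)}E_{p}(\nabla^{k}u_{j}-z_{i,j})\dd x\le\lambda_{i}^{2}.
$$
By lower semicontinuity, every cluster point $z_{i}$ of $(z_{i,j})_{j}$ satisfies $\fint_{B_{r_{i}}(x)}E_{p}(D^{k}\bar u-z_{i})\le\lambda_{i}^{2}$. Hence $|D^{k}\bar u-z_{i}\Leb|(B_{r_{i}}(x))\le C\lambda_{i}r_{i}^{n}$ for all $i$ and all $x\in B_{r/2}(x_{0})$. It follows that $D^{k}_{s}\bar u$ vanishes on $B_{r/2}(x_{0})$ and, by Campanato's criterion, that $\bar u$ is $\CC^{k,\alpha}_{\mathrm{loc}}$ there.

The same two bounds give $\limsup_{j}\fint_{B_{r_{i}}(x)}E_{p}(\nabla^{k}(u_{j}-\bar u))\le C\lambda_{i}^{2}$. We cover $B_{r/2}(x_{0})$ by at most $C(r/r_{i})^{n}$ such balls and let $i\to\infty$, to conclude that
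\begin{equation}\label{eq:strong}
\int_{B_{r/2}(x_{0})}E_{p}\bigl(\nabla^{k}(u_{j}-\bar u)\bigr)\dd x\to0 .
\end{equation}
Now take $\varepsilon_{m}\le\varepsilon_{m,1/2}$. By \eqref{eq:strong} and the continuity of $\nabla^{k}\bar u$, for every $\alpha<1$ each $x\in B_{r/2}(x_{0})$ is the centre of a ball on which \eqref{eq:small} holds with $z=\nabla^{k}\bar u(x)$ and threshold $\varepsilon_{m+1,\alpha}$. This proves (a).

\textit{Higher regularity.} In the situation of (a), let $B_{2\sigma}(x)\Subset B_{r/2}(x_{0})$ and $\varphi\in\CC_{c}^{\infty}(B_{\sigma}(x))$. Apply Proposition \ref{prop:comp} on $B_{2\sigma}(x)$ to $u_{j}$ and $b=\bar u$, with a sufficiently large bound $m$. For fixed $\rho$ and $\delta$ we have $X\to0$ by \eqref{eq:strong}. Letting $j\to\infty$ and then $\rho\to0$ gives $\II[\bar u+\varphi,B_{\sigma}(x)]\ge\II[\bar u,B_{\sigma}(x)]$. So $\bar u$ solves the Euler--Lagrange system in $B_{r/2}(x_{0})$.

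If $F$ is $\CC^{2,1}_{\mathrm{loc}}$, the first order difference quotients $f$ of $\bar u$ are locally uniformly bounded. They solve systems $\int\mathbb A(x)[\nabla^{k}f,\nabla^{k}\varphi]\dd x=0$ whose coefficients are averages of $F''$. These coefficients are locally bounded in $\CC^{0,\alpha}$ and Legendre--Hadamard elliptic, uniformly in the step size. The interior Schauder estimate $\|f\|_{\CC^{k,\alpha}(B')}\le C\|f\|_{\LL^{2}(B'')}$ for $B'\Subset B''$ (see \cite[Ch.~6]{Morrey}) shows that $\bar u$ is $\CC^{k+1,\alpha}_{\mathrm{loc}}$. If $F$ is smooth, the usual bootstrap shows that $\bar u$ is smooth. Parts (b) and (c) will be reduced to (a), so these conclusions apply to them too.

\textit{Part} (b). By the choice of $s$ we now have $F_{z}(\xi)=o(|\xi|^{s})$ as $|\xi|\to\infty$. Suppose that $\Phi:=\fint_{B}E_{p}(D^{k}\bar u-z)\le2^{-n}$, and let $x\in B_{r/2}(x_{0})$. Rescale so that $B_{r/2}(x)$ becomes the ball $U$ of radius $8n^{3/2}$ concentric with $R=[0,1]^{n}$; then $\widehat R\subset U$. By the inequalities of Poincar\'e and Jensen, there is a polynomial $a$ with $\nabla^{k}a=z$ such that $w:=\bar u-a$ satisfies $\|w\|_{\LL^{1}(U)}\le C\Phi^{1/2}$. Put $w_{j}:=u_{j}-a$.

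By Lemma \ref{lem:faces} and Fatou's lemma, $\liminf_{j}T_{R}(\nabla^{k-1}w_{j},t)<\infty$ for a.e.\ $t$. By the same lemma, $T_{R}(\nabla^{k-1}w,t)\le C\Phi^{s/p}$ for all $t$ in a set of positive measure. Fix $t$ with both properties, and a subsequence along which $T_{R}(\nabla^{k-1}w_{j},t)$ is bounded. Let $H$ be the operator for $\mathcal K=\{R\}$ and $t_{R}=t$, and put $h_{j}:=Hw_{j}$ and $h:=Hw$.

By \eqref{eq:ext}, $(\nabla^{k}h_{j})$ is bounded in $\LL^{s}$ and $\int_{\Rn\setminus\Gamma}E_{s}(\nabla^{k}h)\le C\Phi$. All these maps vanish outside $\widehat R$. Since $w_{j}\to w$ in $\LL^{1}(U)$, we have $\nabla^{k}h_{j}\to\nabla^{k}h$ pointwise off $\Gamma$. We use \eqref{eq:glue} with $A=tR$, $\tilde u=a+h_{j}$ and $\zeta=h_{j}$, then Vitali's theorem and \eqref{eq:Fz}:
$$
\ell_{m}\int_{R}E_{p}(\nabla^{k}u_{j}-z)\dd x\le\dev(u_{j},U)+\int_{\Rn}F_{z}(\nabla^{k}h_{j})\dd x\longrightarrow\int_{\Rn\setminus\Gamma}F_{z}(\nabla^{k}h)\dd x\le C\Phi .
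$$
If $\Phi$ is small enough in terms of $m$ and $F$, then (a), with threshold $\varepsilon_{m,1/2}$, applies to the ball inscribed in $R$. So $\bar u$ is regular near $x$, and (b) follows after decreasing $\varepsilon_{m}$.

\textit{Part} (c). Pass to a subsequence such that $|\nabla^{k}u_{j}|^{p}\Leb$ converges locally weakly$^{*}$ to a Radon measure $\mu$ on $\Omega$. For a.e.\ $x_{0}\in\Omega$ there are $\theta\in[0,\infty)$ and $z\in\mm$ such that
\begin{equation}\label{eq:leb}
|\mu-\theta\Leb|(B_{r}(x_{0}))+|D^{k}\bar u-z\Leb|(B_{r}(x_{0}))=o(r^{n})\qquad\text{as }r\to0.
\end{equation}
Fix such a point and put $m:=|z|+1$. Let $u_{j,r}$ and $\bar u_{r}$ be the rescalings of $u_{j}$ and $\bar u$ from $B_{r}(x_{0})$ to $B_{1}$. By \eqref{eq:leb} and Poincar\'e's inequality there are polynomials $a_{r}$ with $\nabla^{k}a_{r}=z$ and $\|\bar u_{r}-a_{r}\|_{\LL^{1}(B_{1})}\to0$.

Apply Proposition \ref{prop:comp} to $u_{j,r}$, $b=a_{r}$ and $\varphi=0$, with $\rho$ fixed. Then $\omega_{b}(\rho)=0$. For fixed $\delta$ there are finitely many cubes $R$, and for each of them
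$$
\limsup_{r\to0}\limsup_{j\to\infty}e_{R}\le C+C\limsup_{r\to0}\frac{\mu(\{x_{0}+ry\colon y\in\widehat R\})}{r^{n}|\widehat R|}=C(1+\theta).
$$
This bound does not depend on $\delta$. Therefore
$$
\limsup_{r\to0}\limsup_{j\to\infty}\fint_{B_{r/2}(x_{0})}E_{p}(\nabla^{k}u_{j}-z)\dd x\le C\frac{\delta}{\rho}(1+\theta)^{s/p}.
$$
Letting $\delta\to0$, we see that \eqref{eq:small} holds on all small balls centred at $x_{0}$. So almost every point has a neighbourhood on which $\bar u$ is regular, which proves (c).
\end{proof}
\medskip

\noindent
\textbf{Minimizers without regular points.}
We turn to Theorem \ref{thm:sharp}. A tube of radius $r$ and unit length on which $|\nabla^{k}u|\approx A$ has $p$-energy $A^{p}r^{n-1}$, while closing it off can cost $A^{q}r^{n}$. For $q>\frac{np}{n-1}$ the first quantity can tend to zero while the second stays fixed. We use this to make the boundary values force a tube through each ball of a dense family.

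Since $p<n-1$, we have $\frac{np}{n-1}<\min\{n,p+1\}$. Fix $\gamma\in(\frac{np}{n-1},n)$. Every $q>\frac{np}{n-1}$ close enough to $\frac{np}{n-1}$ satisfies
\begin{equation}\label{eq:exps}
q<\gamma,\qquad q<p+1,\qquad(q-p)\Bigl(1-\frac1\gamma\Bigr)<\frac pn ,
\end{equation}
and we fix such a $q$. We regard $\Rn$ as a subspace of $\RN$ and write $u^{\flat}:=\partial_{1}^{k-1}(u^{1},\dots,u^{n})$. Let $\pi\colon\mm\to\R^{n\times n}$ be the linear map with $\pi\nabla^{k}u=\nabla u^{\flat}$.

\begin{lemma}\label{lem:G}
Let $\Pi(\xi):=|\det\xi|+|\xi e_{n}|^{\gamma}$. There is a quasiconvex Lipschitz function $G$ on $\R^{n\times n}$ such that
\begin{itemize}
\item[(i)] $(|\xi|-1)_{+}\le G(\xi)\le C\min\{|\xi|,|\xi|^{\gamma}\}$;
\item[(ii)] $G(\xi)=0$ if $|\xi|\le1$ and $\xi e_{n}=0$;
\item[(iii)] for each $M$ there is $C_{M}$ with $\Pi(\xi)\le C_{M}G(\xi)$ for $|\xi|\le M$.
\end{itemize}
\end{lemma}

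\begin{proof}
We argue as in \cite{Zhang}. Let $f(\xi):=\min\{\Pi(\xi),1\}+(|\xi|-1)_{+}$ and $D:=(0,1)^{n}$. Let
$$
G(\xi):=\inf\Bigl\{\int_{D}f(\xi+\nabla\varphi)\dd x\colon\varphi\in\CC_{c}^{\infty}(D,\Rn)\Bigr\}
$$
be the quasiconvex envelope of $f$ (see \cite[Ch.~6]{Dacorogna}). Properties (i) and (ii) follow from $G\le f$ and Jensen's inequality. Being separately convex and of linear growth, $G$ is Lipschitz.

Let $|\xi|\le M$, $\varphi\in\CC_{c}^{\infty}(D,\Rn)$ and $e:=\int_{D}f(\xi+\nabla\varphi)$. Let $\tilde\varphi$ be the truncation of $\varphi$ on $\Rn$ at level $2(M+1)$. By \eqref{eq:trunc}, $Z:=\{\varphi\ne\tilde\varphi\}$ has measure at most $Ce$. The function $\Pi$ is polyconvex, $\tilde\varphi$ has compact support, and $\nabla\tilde\varphi=0$ a.e.\ outside $D\cup Z$. Since $|\xi+\nabla\tilde\varphi|\le C_{M}$, we get
$$
\Pi(\xi)\le\int_{D\cup Z}\Pi(\xi+\nabla\tilde\varphi)\dd x\le C_{M}\int_{D\setminus Z}f(\xi+\nabla\varphi)\dd x+C_{M}|Z|\le C_{M}e .
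$$
Taking the infimum over $\varphi$ proves (iii).
\end{proof}

For $A\ge1$ put $G_{A}(\xi):=A^{q}G(\xi/A)$, so that $\Lip(G_{A})\le CA^{q-1}$. Fix a mollifier $\phi$ on $\R^{n\times n}$ that is a product of even, smooth, compactly supported probability densities in the $n^{2}$ entries. Put $\widetilde G_{A}(z):=(G_{A}*\phi)(\pi z)$. This integrand is quasiconvex and Lipschitz on $\mm$. By separate convexity and Lemma \ref{lem:G}(i),
\begin{equation}\label{eq:GA}
\begin{gathered}
G_{A}(\pi z)\le\widetilde G_{A}(z)\le G_{A}(\pi z)+CA^{q-1},\\
\widetilde G_{A}(z)\le C\min\bigl\{(1+|z|)^{q},A^{q-\gamma}(1+|z|)^{\gamma}\bigr\}.
\end{gathered}
\end{equation}

Next we fix a smooth profile $\vartheta\colon\R^{n-1}\to\Rn$, supported in the unit ball, such that $\theta:=\partial_{1}^{k-1}\vartheta$ satisfies
$$
|\nabla\theta|\le1,\qquad\kappa:=\frac1n\Bigl|\int_{\R^{n-1}}\det(\nabla\theta\,|\,\theta)\dd y\Bigr|>0 .
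$$
To find one, start from $\theta(y)=\psi(y)(y,1)$, where $\psi\ge0$ is a nonzero test function; here $\det(\nabla\theta\,|\,\theta)=\psi^{n}$. Replace $\theta$ by $\theta(\cdot+te_{1})-2\theta+\theta(\cdot-te_{1})$ with $t$ large. This multiplies the integral by $2+(-2)^{n}\ne0$, and it provides one more compactly supported primitive in $y_{1}$. Do this $k-1$ times, and then rescale the dependent and independent variables.

Write $x=(x',x_{n})$. Given a ball $B\Subset\Omega$ with centre $x_{0}$, put $\beta:=(1-|x_{0}'|^{2})^{1/2}$ and fix $\chi\in\CC_{c}^{\infty}(\R)$ with $\chi=1$ on $[-2/\beta,2/\beta]$. For $\eta\in(0,1)$ and large $A$ put $r:=\eta A^{-q/n}$, and define the tube and its caps by
$$
\tube(x):=Ar^{k}\vartheta\Bigl(\frac{x'-x_{0}'}{r}\Bigr),\qquad
\caps(x):=\tube(x)\Bigl[\chi\Bigl(\frac{x_{n}-\beta}{r}\Bigr)+\chi\Bigl(\frac{x_{n}+\beta}{r}\Bigr)\Bigr].
$$
For large $A$ we have $\tube=\caps$ near $\partial\Omega$. With constants depending on $B$, both maps have $k$-th derivatives bounded by $CA$, and $\caps$ is supported within distance $Cr$ of the boundary points $(x_{0}',\pm\beta)$. Since $q>\frac{np}{n-1}$, we have $A^{p}r^{n-1}\to0$ as $A\to\infty$. Therefore
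\begin{equation}\label{eq:norms}
\|\caps\|_{\WW^{k,q}(\Rn)}^{q}\le C\eta^{n},\qquad\|\caps\|_{\WW^{k,p}(\Rn)}+\|\tube\|_{\WW^{k,p}(\Omega)}\to0 .
\end{equation}
By Lemma \ref{lem:G}(ii), $G_{A}(\nabla\tube^{\flat})=0$. Let $v\in\CC^{\infty}(\overline\Omega)$ be fixed. Using the first line of \eqref{eq:GA} on the tube and the second off it, together with \eqref{eq:exps}, we get
\begin{equation}\label{eq:cheap}
\int_{\Omega}\widetilde G_{A}\bigl(\nabla^{k}(v+\tube)\bigr)\dd x\le C(v)\bigl(A^{q-1}r^{n-1}+A^{q-\gamma}\bigr)\to0 .
\end{equation}
So joining the caps by the tube is cheap. The next lemma shows that every cheap way of joining them takes large values in $B$.

\begin{lemma}\label{lem:rigid}
Given $B$ and $\eta$, there is $c_{0}>0$ such that the following holds for each $g_{0}\in\CC_{c}^{\infty}(\Rn,\RN)$, each $M\ge1$ and all $A\ge A_{0}(B,\eta,g_{0},M)$. If $w\in\WW^{1,p}(\Rn,\Rn)$ satisfies
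$$
w=(g_{0}+\caps)^{\flat}\ \text{ outside }\Omega,\qquad\|\nabla w\|_{\LL^{p}(\Rn)}\le M,\qquad\int_{\Omega}G_{A}(\nabla w)\dd x\le c_{0},
$$
then $|\{x\in B\colon|w(x)|>M\}|>A^{-q}$.
\end{lemma}

\begin{proof}
We take $c_{0}\le1$. Constants $C_{B}$ are independent of $c_{0},\eta,g_{0},M,A$, and constants $C$ are independent of $A$ and $w$. For large $A$ we have $|\nabla w|\le C_{1}A$ outside $\Omega$, where $C_{1}\ge2$ depends only on $B$. Let $\tilde w$ be the truncation of $w$ at level $C_{1}A$, which has compact support, and let $Z:=\{w\ne\tilde w\}$. Since $G_{A}(\xi)\ge\frac12A^{q-1}|\xi|$ for $|\xi|\ge2A$, \eqref{eq:trunc} gives
$$
|\nabla\tilde w|\le C_{B}A,\qquad|Z|\le C_{B}c_{0}A^{-q}.
$$
We use these bounds on $Z$, Lemma \ref{lem:G}(iii) on $\Omega\setminus Z$, and the explicit form of $w$ outside $\Omega$. This yields
\begin{equation}\label{eq:wt}
\int_{\Omega}|\det\nabla\tilde w|\dd x\le C_{B}c_{0}A^{n-q},\qquad\|\partial_{n}\tilde w\|_{\gamma}\le CA^{1-q/\gamma},\qquad\|\nabla\tilde w\|_{p}\le C,
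\end{equation}
where the norms are taken on $\Rn$. With $p^{*}=\frac{np}{n-p}$, Sobolev's inequality gives $\|\tilde w\|_{p^{*}}\le C$. The Lipschitz bound then gives $\|\tilde w\|_{\infty}^{p^{*}}(\|\tilde w\|_{\infty}/A)^{n}\le C$, that is, $\|\tilde w\|_{\infty}\le CA^{1-p/n}$. By interpolation,
\begin{equation}\label{eq:interp}
\|\tilde w\|_{a}\le CA^{1-\frac pn-\frac pa}\quad(p^{*}\le a\le\infty),\qquad\|\nabla\tilde w\|_{b}\le CA^{1-\frac pb}\quad(p\le b\le\infty).
\end{equation}

Fix a smooth function $\zeta(x)=\zeta_{1}(x')\zeta_{2}(x_{n})$ with values in $[0,1]$ such that $\zeta=1$ near $(x_{0}',\beta)$, $\zeta=0$ near $(x_{0}',-\beta)$, and $\partial_{n}\zeta$ is supported in $B$. We estimate
$$
\mathcal J:=A^{q-n}\Bigl|\int_{\Rn}\zeta\det\nabla\tilde w\dd x\Bigr|
$$
in two ways. On the upper cap, $\det\nabla\caps^{\flat}=A^{n}\chi^{n-1}\chi'\det(\nabla\theta\,|\,\theta)$. The part of this cap where $x_{n}>\beta+2r/\beta$ lies outside $\Omega$, and the part where $x_{n}<\beta-2r/\beta$ lies inside. Hence
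$$
\Bigl|\int_{\Rn\setminus\Omega}\zeta\det\nabla\caps^{\flat}\dd x\Bigr|=\kappa A^{n}r^{n}=\kappa\eta^{n}A^{n-q}.
$$
Replacing $\caps^{\flat}$ by $w$ changes this integral by at most $C(1+A^{n-1}r^{n})=o(A^{n-q})$. Replacing $w$ by $\tilde w$ changes it by at most $C_{B}A^{n}|Z|$. Together with \eqref{eq:wt} this gives $\mathcal J\ge\kappa\eta^{n}-C_{B}c_{0}-o(1)$. We fix $c_{0}$ so small that $\mathcal J\ge\frac12\kappa\eta^{n}$ for large $A$.

On the other hand, $\int\zeta\det\nabla\tilde w=-\int\tilde w^{1}\det\nabla(\zeta,\tilde w^{2},\dots,\tilde w^{n})$. Expanding the last determinant along its $n$-th column, we find
$$
\mathcal J\le CA^{q-n}\int_{B}|\tilde w||\nabla\tilde w|^{n-1}\dd x+CA^{q-n}\int_{\Rn}|\tilde w||\partial_{n}\tilde w||\nabla\tilde w|^{n-2}\dd x=:\mathcal J_{1}+\mathcal J_{2}.
$$
Since $\frac1{p^{*}}+\frac{n-2}{p}>1-\frac1n>1-\frac1\gamma$, there are $a\ge p^{*}$ and $b\ge p$ with $\frac1a+\frac{n-2}{b}=1-\frac1\gamma$. By H\"older's inequality, \eqref{eq:wt}, \eqref{eq:interp} and \eqref{eq:exps},
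$$
\mathcal J_{2}\le CA^{(q-p)(1-1/\gamma)-p/n}\to0 .
$$
Suppose that the conclusion fails. Then $|\tilde w|\le M$ on $B$ outside a set of measure at most $CA^{-q}$. By \eqref{eq:interp} and \eqref{eq:exps},
$$
\mathcal J_{1}\le CA^{q-n}\bigl(A^{n-1-p}+A^{1-p/n}A^{n-1}A^{-q}\bigr)=C\bigl(A^{q-1-p}+A^{-p/n}\bigr)\to0 .
$$
For large $A$ this contradicts the lower bound on $\mathcal J$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Choose balls $B^{i}\Subset\Omega$, $i\ge1$, such that every ball in $\Omega$ contains $B^{i}$ for infinitely many $i$. Write $\|\cdot\|$ for the sum of the norms of $\WW^{k,p}(\Rn)$ and $\WW^{k,q}(\Rn)$. Starting from $F_{0}=E_{p}$, $g_{0}=0$ and $\tau_{0}=1$, we shall construct
$$
F_{i}=F_{i-1}+\tau_{i-1}\widetilde G_{A_{i}},\qquad g_{i}=g_{i-1}+\caps_{i},\qquad\|\caps_{i}\|\le\tau_{i-1},\qquad0<\tau_{i}\le\tfrac12\tau_{i-1},
$$
where $\caps_{i}$ is supported within distance $1/i$ of $\partial\Omega$. For any such choices the limits $F$ and $g$ exist, and $g$ is smooth in $\Omega$. With $f_{i}:=g-g_{i}$ we have
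\begin{equation}\label{eq:tails}
\|f_{i}\|\le2\tau_{i},\qquad0\le F(z)-F_{i}(z)\le C\tau_{i}(1+|z|)^{q}.
\end{equation}
The function $F-E_{p}=\bigl((\sum_{i}\tau_{i-1}G_{A_{i}})*\phi\bigr)\circ\pi$ is smooth and quasiconvex, so (i) holds.

Put $\II_{i}[u]:=\int_{\Omega}F_{i}(\nabla^{k}u)\dd x$. Since $F_{i}-E_{p}$ is Lipschitz, $\II_{i}$ is Lipschitz on bounded subsets of $\WW^{k,p}(\Omega)$. Its infimum $\mu_{i}$ over $g_{i}+\WW_{0}^{k,p}(\Omega)$ therefore equals its infimum over $g_{i}+\CC_{c}^{\infty}(\Omega)$. Let $\mu_{\infty}$ be the infimum of $\II[\cdot,\Omega]$ over $\WW^{k,q}_{g}$.

\textit{Step 1: The $i$-th choice.} Let $L_{i}$ be a Lipschitz constant for $\II_{i-1}$ on the ball of radius $i$ in $\WW^{k,p}(\Omega)$. Consider the tube and caps for $B=B^{i}$. By \eqref{eq:norms} we can fix $\eta$ such that $\|\caps\|\le\tau_{i-1}$ for all large $A$. Let $c_{i}$ be the constant of Lemma \ref{lem:rigid} for $B^{i}$ and $\eta$, and put $\sigma_{i}:=\tau_{i-1}c_{i}/10$.

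Pick $v\in g_{i-1}+\CC_{c}^{\infty}(\Omega)$ with $\II_{i-1}[v]<\mu_{i-1}+\sigma_{i}$. On $\Omega$, the map $v+\tube$ belongs to $g_{i-1}+\caps+\CC_{c}^{\infty}(\Omega)$. By \eqref{eq:norms} and \eqref{eq:cheap}, we can take $A=A_{i}$ so large that $\caps_{i}:=\caps$ has the required support, Lemma \ref{lem:rigid} applies with $g_{i-1}$ and $M=i$, and
\begin{equation}\label{eq:choiceA}
\mu_{i}\le\mu_{i-1}+\sigma_{i},\qquad L_{i}\|\caps_{i}\|_{\WW^{k,p}(\Rn)}\le\sigma_{i}.
\end{equation}
Next pick $v'\in g_{i}+\CC_{c}^{\infty}(\Omega)$ with $\II_{i}[v']<\mu_{i}+\sigma_{i}$. By \eqref{eq:tails} we can take $\tau_{i}$ so small that, whatever the later choices,
\begin{equation}\label{eq:choicetau}
\begin{gathered}
\mu_{\infty}\le\II[v'+f_{i},\Omega]\le\mu_{i}+\sigma_{i},\qquad L_{i}\|f_{i}\|\le\sigma_{i},\\
\Lip(G_{A_{i}})\|\nabla f_{i}^{\flat}\|_{\LL^{1}(\Omega)}\le\tfrac12c_{i},\qquad|\{|f_{i}^{\flat}|>1\}|\le\tfrac12A_{i}^{-q}.
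\end{gathered}
\end{equation}

\textit{Step 2: Proof of} (ii). Let $\bar u$ minimize $\FF_{g}$. By Proposition \ref{prop:seq}, it is the limit of a minimizing sequence $(u_{j})\subset\WW^{k,q}_{g}$, which we extend by $g$ to $\Rn$. This sequence is bounded in $\WW^{k,p}(\Rn)$, so $u_{j}^{\flat}\to\bar u^{\flat}$ in $\LL^{1}(\Omega)$. Let $i$ be so large that $\|u_{j}\|_{\WW^{k,p}}$, $\|u_{j}-f_{l}\|_{\WW^{k,p}}$ and $\|\nabla(u_{j}-f_{l})^{\flat}\|_{p}$ are less than $i$ for all $j$ and $l$. By \eqref{eq:choiceA} and \eqref{eq:choicetau}, for large $j$ we have
$$
\II[u_{j},\Omega]\le\mu_{\infty}+\sigma_{i}\le\mu_{i-1}+3\sigma_{i}.
$$
Since $f_{i-1}=\caps_{i}+f_{i}$, we also have
$$
\II_{i-1}[u_{j}]\ge\II_{i-1}[u_{j}-f_{i-1}]-2\sigma_{i}\ge\mu_{i-1}-2\sigma_{i}.
$$
Subtracting and using \eqref{eq:GA}, we get $\int_{\Omega}G_{A_{i}}(\nabla u_{j}^{\flat})\dd x\le5\sigma_{i}/\tau_{i-1}=\frac12c_{i}$. By \eqref{eq:choicetau}, the map $w=(u_{j}-f_{i})^{\flat}$ then satisfies the hypotheses of Lemma \ref{lem:rigid}, and it follows that
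$$
|\{x\in B^{i}\colon|u_{j}^{\flat}(x)|>i-1\}|\ge\tfrac12A_{i}^{-q}.
$$
Letting $j\to\infty$ gives $\|\bar u^{\flat}\|_{\LL^{\infty}(B^{i})}\ge i-1$. This holds for all large $i$, so $\bar u^{\flat}$ is essentially unbounded on every ball in $\Omega$.
\end{proof}

\end{document}
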